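\documentclass[a4paper,12pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{defn}{Definition}
\newtheorem{theo}[defn]{Theorem}
\newtheorem{lemme}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\newtheorem*{theo*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{dis}[defn]{Discussion}
\newtheorem*{ex}{Examples}
\newtheorem*{rem}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Zin}{Z^{\mathrm{in}}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}

\title{Euler characteristic and uniqueness\\ of fillings of Brieskorn manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}
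\subsection{Motivation}
Let $W$ be a Liouville domain with contact boundary $(\Sigma,\xi)$. Fauck's thesis \cite{Fau} starts from two questions: does the smooth manifold $\Sigma$ determine $\xi$, and does $(\Sigma,\xi)$ determine $W$? The first has a negative answer in great generality \cite{Ust,Fau,Laz1,Fau2}, and Brieskorn manifolds are the classical counterexamples. This paper treats the second question for the same manifolds.

In dimension 3, Ohta and Ono \cite{OO} showed that the link of a simple singularity has only one minimal filling up to diffeomorphism. In higher dimensions, the model for all uniqueness results is the theorem of Eliashberg, Floer and McDuff \cite{McD} on the standard sphere. It was extended to subcritically fillable manifolds by Barth, Geiges and Zehmisch \cite{BGZ} and, on the level of cohomology, to flexibly fillable ones by Lazarev \cite{Laz1} and Zhou \cite{Zho1}. In these cases the symplectic homology of the filling vanishes, which it does not for Milnor fibres. The result closest to ours is due to Kwon and Oba \cite{KO}, who proved uniqueness for the unit cotangent bundles of odd-dimensional spheres, i.e.\ for the exponents $(2,\dots,2)$. See also \cite{Zho3} for filling rigidity obtained from Rabinowitz-Floer homology. On the other hand, there are contact manifolds with infinitely many Stein fillings \cite{Oba,Zho2}, and contact spheres with arbitrarily many \cite{Laz2}.

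For the Brieskorn manifolds with exponents $(2,2,2,a_3,\dots,a_n)$, it is shown in \cite{Fau} that Rabinowitz-Floer homology does not depend on the filling. This leaves open whether the fillings themselves agree. As far as we know, even the rank of the homology of a Stein filling of Ustilovsky's exotic contact spheres has not been bounded. We will show that the contact structure determines the Euler characteristic of every Liouville filling and, for these spheres, the diffeomorphism type of the Stein filling (apart from three dimensions). The new ingredient is a relation between holomorphic curves of genus zero and of genus one.

\subsection{Preliminaries}\label{secprel}
A \textbf{\textit{Liouville filling}} of $(\Sigma,\xi)$ is a compact connected exact symplectic manifold $(W^{2n},d\lambda)$ with $\partial W=\Sigma$ and $\ker\lambda|_\Sigma=\xi$, whose Liouville vector field points outwards. A \textbf{\textit{Stein filling}} is a Liouville filling which comes from a Stein domain. It has a handle decomposition with handles of index at most $n$.

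Let $p:(\C^{n+1},0)\to(\C,0)$ be holomorphic with an isolated critical point. Its \textbf{\textit{link}} $\Sigma$ is the intersection of $\{p=0\}$ with a small sphere, with the contact structure $\xi$ of complex tangencies. Up to contactomorphism, one may use a small level set of any strictly plurisubharmonic function with a minimum at $0$ instead of the sphere \cite{CNP}. The \textbf{\textit{Milnor fibre}} $V$ is the intersection of $\{p=t\}$ with the corresponding ball, for $t\neq0$ small. It is a Stein filling of $(\Sigma,\xi)$ whose complex tangent bundle is stably trivial. By \cite{Mil}, $\Sigma$ is $(n-2)$-connected and $V$ is homotopy equivalent to a wedge of $\mu$ spheres of dimension $n$, where $\mu$ is the \textbf{\textit{Milnor number}}.

\begin{defn}
An isolated hypersurface singularity is of \textbf{type cA} if the Hessian of $p$ at $0$ has rank at least 2. Equivalently, in suitable coordinates it is given by
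\[uv=f(z_1,\dots,z_{n-1}).\]
\end{defn}

\begin{ex}~
\begin{itemize}
\item The Brieskorn manifold $\Sigma_a$, $a=(a_0,\dots,a_n)$, is the link of $z_0^{a_0}+\dots+z_n^{a_n}$ and has $\mu=\prod(a_k-1)$. It is of type cA as soon as two exponents are equal to 2. This includes Ustilovsky's spheres $\Sigma_{(2,\dots,2,k)}$ with $n$ and $k$ odd, and the exotic spheres $\Sigma_{(2,\dots,2,3,6k-1)}$ with $n\geq4$ even \cite{Bri}.
\item For $n\geq3$, all simple singularities $A_k,D_k,E_6,E_7,E_8$ are of type cA.
\item Every isolated singularity becomes of type cA after adding two squares.
\end{itemize}
\end{ex}

\subsection{Outline and main result}
In Section \ref{seccap}, we embed the Milnor fibre into a projective conic bundle and replace it by an arbitrary filling $W$. Capping off a filling by a manifold ruled by spheres is the method of \cite{McD}. In Section \ref{secGW}, we study the closed manifold $Z$ obtained in this way. Associativity of the quantum product gives one linear equation between $\chi(Z)$ and an unknown trace. Getzler's genus one relation \cite{Get} gives a second one, and together they determine $\chi(Z)$. That genus one invariants tie traces on cohomology to the Chern class $c_{n-1}$ is familiar from the Virasoro constraints \cite{EHX,Liu}; we know of no earlier use of this for fillings. Section \ref{secfill} contains the proofs of the following statements, and Appendix \ref{conventions} lists our conventions.

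\begin{theo*}[Main Theorem]~\\
Let $(\Sigma,\xi)$, $\dim\Sigma=2n-1\geq5$, be the link of an isolated singularity of type cA, for example a Brieskorn manifold with two exponents equal to 2. Let $V$ be the Milnor fibre and $\mu$ the Milnor number.
\begin{itemize}
\item[a)] Every Liouville filling $W$ of $(\Sigma,\xi)$ satisfies
\[\chi(W)=\chi(V)=1+(-1)^n\mu.\]
\item[b)] If $\Sigma$ is a rational homology sphere, then every Stein filling has the same Betti numbers as $V$.
\item[c)] If $\Sigma$ is a homotopy sphere, then every Stein filling $W$ is homotopy equivalent to $V$. It is diffeomorphic to $V$ if $n$ is odd and $n\neq15,31,63$, or if $n$ is even and $c_{n/2}(W)=0$. For $n=15,31,63$ there are at most two diffeomorphism types.
\end{itemize}
\end{theo*}

Note that a) makes no assumption on the Chern classes or the fundamental group of $W$. By c), for $n$ odd and $n\neq 15,31,63$, the only Stein filling of Ustilovsky's sphere $\Sigma_{(2,\dots,2,k)}$ is, up to diffeomorphism, the linear plumbing of $k-1$ copies of $T^\ast S^n$.

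\begin{cor*}
Let $\Sigma$ be as in the Main Theorem, and let $\Sigma'$ be the link of any isolated hypersurface singularity of the same dimension, with Milnor number $\mu'$.
\begin{itemize}
\item If $\Sigma'$ is contactomorphic to $\Sigma$, then $\mu'=\mu$.
\item If $\Sigma$ is a rational homology sphere and there is a Weinstein cobordism from $\Sigma'$ to $\Sigma$, then $\mu'\leq\mu$.
\end{itemize}
\end{cor*}

\section{Capping off a filling}\label{seccap}
In this section and the next, $(\Sigma,\xi)$ is the link of $uv=f(z)$ with $z\in\C^m$ and $m=n-1\geq2$, and $(W,\lambda)$ is an arbitrary Liouville filling of it.

\subsection{A conic bundle containing the Milnor fibre}
By finite determinacy, we may assume that $f$ is a polynomial. By resolution of indeterminacies, there is a smooth projective variety $B\subset\PP^N$ which contains $\C^m$ as a Zariski open subset and on which $f$ extends to a morphism $g:B\to\PP^1$. Let $\mathbb{B}$ be a small closed round ball, centred at $0\in\C^m\subset B$, in an affine chart of $\PP^N$. Then
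\[\Delta:=B\cap\mathbb{B}\subset\C^m\]
is diffeomorphic to a closed ball.

Put $L:=g^\ast\mathcal{O}(1)$. Over $\C^m$, we trivialize $L$ by a section with divisor $g^\ast(\infty)$. For $t\in\C$, let $s_t$ be the section of $L$ which equals $f-t$ in this trivialization. Consider the projective manifold
\[P:=\PP(\mathcal{O}\oplus L)\times\PP^1\longrightarrow B\]
with fibre coordinates $u=u_1/u_0\in L\cup\{\infty\}$ and $v=v_1/v_0\in\C\cup\{\infty\}$. It contains $\C^2\times\Delta$. Fix a K\"ahler form $\omega$ on $P$. Near the origin of $\C^2\times\Delta$ it has a potential $\rho$ with a non-degenerate minimum $\rho(0)=0$. Choose first $\varepsilon>0$ and then $t\neq0$ sufficiently small. Then $t$ is a regular value of $g$, and we define
\[F:=g^{-1}(t),\qquad Y:=\{u_1v_1=s_t\,u_0v_0\}\subset P,\qquad V:=Y\cap\{\rho\leq\varepsilon\}.\]
Here, $V$ is the Milnor fibre. It is a Liouville domain for $\omega$, it lies in the interior of $\C^2\times\Delta$, and its contact boundary is $(\Sigma,\xi)$.

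\begin{dis}\label{disY}
The variety $Y$ is the blow-up of $B\times\PP^1$ along $F\times\{0\}$. In particular it is smooth, and
\begin{equation}\label{eqchiY}
\chi(Y)=2\chi(B)+\chi(F).
\end{equation}
The fibres of the projection $\pi:Y\to B$ over $B\setminus F$ are spheres with trivial normal bundle. The fibres over $F$ are pairs of spheres meeting in one point. There are two disjoint holomorphic sections
\[D:=Y\cap\{v=\infty\},\qquad D':=Y\cap\{u=\infty\},\]
which miss $V$. In each singular fibre, one sphere meets $D$ and the other meets $D'$. The section $D$ is a regular fibre of $v$, so its normal bundle is trivial. The section $D'$ is the proper transform of $B\times\{0\}$, so its normal bundle is $L^{-1}$.
\end{dis}

After multiplying $\lambda$ by a small constant and attaching a piece of the symplectization, we may assume that $W$ and $V$ induce the same contact form on $\Sigma$. We obtain a closed symplectic manifold
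\[(Z,\omega):=(Y\setminus\operatorname{int}V)\cup_\Sigma W.\]
Fix a compatible almost complex structure $J$ on $Z$ which is the complex structure of $Y$ outside $W$. The map $\pi$ is still defined and holomorphic on $Z\setminus W$. We call
\[\Zin:=\big(\pi^{-1}(\Delta)\setminus V\big)\cup W\]
the \textbf{\textit{inner part}} of $Z$.

Let $x,y\in H^2(Z;\Z)$ be Poincar\'e dual to $D$ and $D'$. Choose a regular fibre $G\neq F$ of $g$ which is disjoint from $\Delta$. By Discussion \ref{disY}, we have
\begin{equation}\label{eqcup}
x^2=0,\qquad xy=0,\qquad y^2\text{ is dual to }-\big[D'\cap\pi^{-1}(G)\big].
\end{equation}
Let $\mathcal{H}$ be the set of hyperplanes in $\PP^N$ which miss $\mathbb{B}$. For $H\in\mathcal{H}$, the divisor $\pi^{-1}(H\cap B)$ lies in $Z\setminus\Zin$. As $\mathcal{H}$ is connected, all these divisors define the same class $h\in H^2(Z;\Z)$. Finally, let $A\in H_2(Z;\Z)$ be the class of a smooth fibre of $\pi$ over $B\setminus\Delta$. It satisfies
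\[h\cdot A=0,\qquad x\cdot A=y\cdot A=1,\qquad c_1(A)=2.\]

\subsection{Holomorphic curves}
By a \textbf{\textit{curve}} we mean a non-constant $J$-holomorphic map from a closed connected Riemann surface to $Z$. The next lemma is the only place where the exactness of $W$ is used.

\begin{lemme}\label{lemcurves}
Every curve $C$ satisfies $h\cdot C\geq0$. If $h\cdot C=0$, then
\begin{itemize}
\item[i.] $C$ lies in $\Zin$ or in a fibre of $\pi$ over a point of $B\setminus\Delta$;
\item[ii.] $x\cdot C\geq0$, $y\cdot C\geq0$ and $x\cdot C+y\cdot C>0$.
\end{itemize}
\end{lemme}
\begin{proof}
There is an $H\in\mathcal{H}$ whose divisor does not contain $C$. Positivity of intersections gives $h\cdot C\geq0$. Assume from now on that $h\cdot C=0$.

Suppose that $C$ passes through a point over $b\in B\setminus\Delta$. As $\mathbb{B}$ is convex, the elements of $\mathcal{H}$ through $b$ form a non-empty open subset of the space of all hyperplanes through $b$. Hence their intersection is $\{b\}$. Each of the corresponding divisors meets $C$, and therefore contains $C$, since $h\cdot C=0$. Thus $C\subset\pi^{-1}(b)$, which proves i.

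The class $h$ is ample on $D$ and on $D'$, so $C$ lies in neither of them. This gives $x\cdot C\geq0$ and $y\cdot C\geq0$. Assume that both numbers vanish, so that $C$ misses $D\cup D'$. Every component of a fibre of $\pi$ meets $D\cup D'$. By i., $C$ therefore lies in
\[\Zin\setminus(D\cup D')=(U\setminus V)\cup W,\qquad U:=Y\cap(\C^2\times\Delta).\]
The form $\omega$ is exact on $U$, because $\C^2\times\Delta$ is contractible, and it is exact on $W$. As $n\geq3$, we have $H^1(\Sigma;\mathbb{R})=0$. By Mayer-Vietoris, $\omega$ is exact on $(U\setminus V)\cup W$. This set hence contains no curve, a contradiction.
\end{proof}

Let $S\subset H_2(Z;\Z)$ be the monoid generated by the classes of curves of genus at most one. We set
\[S_A:=\{\beta\in S\mid A-\beta\in S\},\qquad\mathcal{B}:=\{\beta\in S_A\mid x\cdot\beta=1,\ y\cdot\beta=0\}.\]
Both sets are finite by Gromov compactness.

\begin{cor}\label{corclasses}
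The set $S_A$ is the disjoint union of $\{0\}$, $\{A\}$, $\mathcal{B}$ and $A-\mathcal{B}$. A stable map of genus at most one with class in $S_A$ lies either in $\Zin$ or in a single fibre of $\pi$ over $B\setminus\Delta$.
\end{cor}
\begin{proof}
Write $A$ as a sum of classes of curves. As $h\cdot A=0$, Lemma \ref{lemcurves} shows that $h$ vanishes on each summand. As $x\cdot A=y\cdot A=1$, part ii.\ shows that there is either one summand, or there are two, on which $(x,y)$ takes the values $(1,0)$ and $(0,1)$. This proves the first claim. The second follows from part i., because stable maps have connected domains.
\end{proof}

\begin{rem}
We know nothing about the curves in $\Zin$ beyond their intersection numbers with $D$ and $D'$. In particular, $\mathcal{B}$ may have many elements, with different Chern numbers.
\end{rem}

\section{Gromov-Witten invariants}\label{secGW}
The aim of this section is to compute $\chi(Z)$. We write $H^\ast:=H^\ast(Z;\Q)$.

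\subsection{The properties that we use}
Let $\langle a_1,\dots,a_k\rangle_{g,\beta}\in\Q$ denote the Gromov-Witten invariant of $(Z,\omega)$ of genus $g$ and class $\beta$ with insertions $a_i\in H^\ast$. These invariants are defined for all closed symplectic manifolds and satisfy the axioms of Kontsevich and Manin \cite{KM}; see \cite{FO,LT}, or \cite{HS,Hir} for a recent construction. We need the following standard facts.
\begin{itemize}
\item[(GW1)] \textit{Enumerative meaning.} Represent the Poincar\'e duals of the $a_i$ by smooth cycles. If no $J$-holomorphic stable map of genus $g$ and class $\beta$ sends its marked points to these cycles, then the invariant is zero. If all such maps are regular embedded spheres at which the evaluation map is transverse to the cycles, then the invariant is their signed count.
\item[(GW2)] \textit{Divisors and the unit.} For $\beta\neq0$ and $e\in H^2$, we have
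\[\langle a_1,\dots,a_k,e\rangle_{g,\beta}=(e\cdot\beta)\,\langle a_1,\dots,a_k\rangle_{g,\beta}.\]
An invariant of genus zero with at least four insertions vanishes if one of them is $1$.
\item[(GW3)] \textit{Constant maps.} We have $\langle a,b,c\rangle_{0,0}=\int_Zabc$ and $\langle a_1,\dots,a_k\rangle_{0,0}=0$ for $k\geq4$. In genus one,
\[\langle a\rangle_{1,0}=-\frac{1}{24}\int_Zc_{n-1}(Z)\,a\qquad\text{and}\qquad\langle a,b\rangle_{1,0}=0.\]
\end{itemize}
Let $R$ be the quotient of the monoid algebra of $S$ over $\Q$, with basis $q^\beta$, by the ideal spanned by all $q^\beta$ with $\beta\notin S_A$. Note that $q^Aq^\beta=0$ in $R$ for all $\beta\neq0$. For $g=0,1$, we set
\[\lla a_1,\dots,a_k\rra_g:=\sum_{\beta\in S_A}\langle a_1,\dots,a_k\rangle_{g,\beta}\,q^\beta\]
and extend this $R$-linearly. We define classes $[a_1,\dots,a_k]\in H^\ast\otimes R$ and operators $M_{a_1,\dots,a_k}$ on $H^\ast\otimes R$ by
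\[\int_Z[a_1,\dots,a_k]\,b=\lla a_1,\dots,a_k,b\rra_0,\qquad M_{a_1,\dots,a_k}(b):=[a_1,\dots,a_k,b].\]
The \textbf{\textit{quantum product}} $a\ast b:=[a,b]$ is associative and graded commutative, with unit $1$. Let $\str$ denote the supertrace, so that $\str(\mathrm{id})=\chi(Z)$.

Getzler \cite{Get} found a linear relation among the codimension two strata in the rational homology of $\overline{\mathcal{M}}_{1,4}$. By the splitting and genus reduction axioms, it gives an identity for the invariants of every closed symplectic manifold. We use it in the form given in \cite{Liu}, with the contractions along loops written as supertraces.

\begin{theo}[\textbf{Getzler}]\label{theoget}
For classes $v_1,\dots,v_4\in H^\ast$ of even degree, the sum of the following expression over all 24 permutations of $v_1,\dots,v_4$ vanishes:
\begin{align*}
&3\,\lla v_1\ast v_2,\,v_3\ast v_4\rra_1-4\,\lla v_1\ast v_2\ast v_3,\,v_4\rra_1-\lla\,[v_1\ast v_2,v_3,v_4]\,\rra_1+2\,\lla\,[v_1,v_2,v_3]\ast v_4\rra_1\\
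&\qquad+\frac16\str M_{[v_1,v_2,v_3],v_4}+\frac1{24}\str M_{[v_1,v_2,v_3,v_4]}-\frac14\str\big(M_{v_1,v_2}M_{v_3,v_4}\big).
\end{align*}
\end{theo}

\subsection{Three invariants which do not see the filling}
For $0\neq\beta\in S_A$, define $\Phi_\beta:H^\ast\to H^\ast$ by $\int_Z\Phi_\beta(a)\,b=\langle a,b\rangle_{0,\beta}$.

\begin{lemme}\label{lemthree}~
\begin{itemize}
\item[i.] $\Phi_A(x)=\Phi_A(y)=1$.
\item[ii.] If $j:B\to Z$ is one of the sections $D,D'$, then $j^\ast\Phi_Aj_\ast$ is the identity of $H^\ast(B;\Q)$.
\item[iii.] $\langle a,y^2\rangle_{1,A-\beta}=0$ for all $a\in H^\ast$ and $\beta\in\mathcal{B}$.
\end{itemize}
\end{lemme}
\begin{proof}
In each case, one constraint lies outside $\Zin$. By Corollary \ref{corclasses}, the relevant stable maps then lie in fibres of $\pi$.

\textit{i.} As $c_1(A)=2$, the invariant $\langle b\rangle_{0,A}$ vanishes unless $b$ has top degree. The only stable map of genus zero and class $A$ through a point over $B\setminus(\Delta\cup F)$ is the fibre through this point. It is regular, since its normal bundle is trivial. By (GW1), $\langle b\rangle_{0,A}=\int_Zb$ for all $b$. The claim follows from (GW2).

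\textit{ii.} We have to show that $\langle j_\ast a,j_\ast b\rangle_{0,A}=\int_Bab$. For dimension reasons, we may assume that $\deg a+\deg b=2m$. Represent the duals of $a$ and $b$ by smooth cycles $\mathfrak{a}$ and $\mathfrak{b}$ in $B$. One of them, say $\mathfrak{a}$, has dimension at most $m<2m$, so we may push it off the ball $\Delta$. We may also assume that $\mathfrak{a}$ and $\mathfrak{b}$ meet transversally in a finite set $I$ which is disjoint from $F$.

The map $\pi$ is a submersion along $j(B)$. Hence there is a smooth section $j':B\to Z\setminus W$ of $\pi$, close to $j$, which differs from $j$ at all points of $I$. We use $j(\mathfrak{a})$ and $j'(\mathfrak{b})$ as constraints. A stable map of class $A$ which meets $j(\mathfrak{a})$ lies in a fibre of $\pi$ over $B\setminus\Delta$. If it also meets $j'(\mathfrak{b})$, then this is the smooth fibre over a point of $I$, and the two marked points have distinct images. So the stable map is this fibre, with no constant components. It is regular, the evaluation map is transverse to the constraints, and its sign is that of the intersection point in $I$. Now apply (GW1).

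\textit{iii.} By (\ref{eqcup}), the dual of $y^2$ is represented by a cycle in $\pi^{-1}(G)$. A stable map of class $A-\beta$ which meets this cycle lies in a fibre over $G$. These fibres are smooth, so the class of the stable map is a multiple of $A$. This is impossible, as $x\cdot(A-\beta)=0$ and $y\cdot(A-\beta)=1$. By (GW1), the invariant vanishes.
\end{proof}

From now on, $\sum_\beta$ denotes the sum over $\beta\in\mathcal{B}$. Corollary \ref{corclasses}, (GW2) and (GW3) give for all $a\in H^\ast$
\begin{equation}\label{eqmult}
\begin{aligned}
x\ast a&=xa+\textstyle\sum_\beta q^\beta\,\Phi_\beta(a)+q^A\Phi_A(a),\\
y\ast a&=ya+\textstyle\sum_\beta q^{A-\beta}\,\Phi_{A-\beta}(a)+q^A\Phi_A(a).
\end{aligned}
\end{equation}
For $\beta\in\mathcal{B}$, we have $\Phi_\beta(y)=0$ by (GW2), as $y\cdot\beta=0$. Together with (\ref{eqcup}) and Lemma \ref{lemthree} i., we obtain
\begin{equation}\label{eqprod}
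\begin{aligned}
x\ast y&=q^A,\\
x\ast x&=\textstyle\sum_\beta q^\beta\,\Phi_\beta(x)+q^A,\\
y\ast y&=y^2+\textstyle\sum_\beta q^{A-\beta}\,\Phi_{A-\beta}(y)+q^A.
\end{aligned}
\end{equation}
The operators $\Phi_\beta$ and $\Phi_{A-\beta}$ count curves which may enter $W$, and we make no attempt to compute them. They will only appear through the number
\[\tau:=\textstyle\sum_\beta\str\big(\Phi_\beta\,\Phi_{A-\beta}\big).\]

\subsection{Two equations for the Euler characteristic}
\begin{prop}\label{propzero}
$\chi(Z)=\tau+2\chi(B)$.
\end{prop}
\begin{proof}
Associativity and (\ref{eqprod}) give $x\ast(y\ast a)=q^Aa$. By (\ref{eqmult}), the coefficient of $q^A$ in this equation reads
\[a=x\,\Phi_A(a)+\textstyle\sum_\beta\Phi_\beta\Phi_{A-\beta}(a)+\Phi_A(ya).\]
We take the supertrace of both sides. The cup product with $x$ equals $j_\ast j^\ast$, where $j$ is the section $D$. By Lemma \ref{lemthree} ii., the first term on the right contributes
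\[\str(j_\ast j^\ast\Phi_A)=\str(j^\ast\Phi_Aj_\ast)=\chi(B).\]
The same argument for $D'$ shows that the last term also contributes $\chi(B)$.
\end{proof}

\begin{prop}\label{propone}
$\displaystyle\chi(Z)=2\tau+\int_Zc_{n-1}(Z)\,(x+y)$.
\end{prop}
\begin{proof}
We apply Theorem \ref{theoget} to $(v_1,v_2,v_3,v_4)=(x,x,y,y)$ and compute the coefficient of $q^A$. Among the 24 permutations, there are 4 with $v_1=v_2=x$, there are 4 with $v_1=v_2=y$, and there are 16 with $\{v_1,v_2\}=\{v_3,v_4\}=\{x,y\}$.

On $S_A$, the classes $x$ and $y$ only take the values $0$ and $1$, and both are $1$ only on $A$. Hence (GW2), (GW3) and Lemma \ref{lemthree} i.\ give
\begin{equation}\label{eqM}
\begin{gathered}
M_{x,x}(a)=x\ast a-xa,\qquad M_{y,y}(a)=y\ast a-ya,\qquad M_{x,y}=q^A\Phi_A,\\
[x,x,y]=[x,y,y]=[x,x,y,y]=q^A.
\end{gathered}
\end{equation}

\noindent\underline{Step 1}: \textit{The first two terms contribute $0$.}\\
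We have $\lla x\ast y,x\ast y\rra_1=0$, since $q^Aq^A=0$. By (\ref{eqprod}), the coefficient of $q^A$ in $\lla x\ast x,y\ast y\rra_1$ is a sum of invariants $\langle\cdot,\cdot\rangle_{1,0}$ and of the invariants $\langle\Phi_\beta(x),y^2\rangle_{1,A-\beta}$. The former vanish by (GW3), the latter by Lemma \ref{lemthree} iii. In the second term, $v_1\ast v_2\ast v_3$ equals $q^Ax$ or $q^Ay$. So only invariants $\langle\cdot,\cdot\rangle_{1,0}$ occur, and they vanish.\medskip

\noindent\underline{Step 2}: \textit{The third term contributes $0$.}\\
The 16 mixed permutations give $M_{x,y}(x\ast y)=0$. For the others, we use $y\ast(x\ast x)=q^Ax$. The coefficient of $q^\beta$ in this equation shows that the cup product $y\,\Phi_\beta(x)$ vanishes for $\beta\in\mathcal{B}$. By (\ref{eqprod}) and (\ref{eqM}), we get
\[[x\ast x,y,y]=y\ast(x\ast x)-y\,(x\ast x)=q^A(x-y).\]
In the same way, $x\ast(y\ast y)=q^Ay$ shows that $x\,\Phi_{A-\beta}(y)=0$. As also $xy^2=0$, we get
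\[[y\ast y,x,x]=x\ast(y\ast y)-x\,(y\ast y)=q^A(y-x).\]
Each of these two classes occurs 4 times, so they cancel.\medskip

\noindent\underline{Step 3}: \textit{The fourth term contributes $-\int_Zc_{n-1}(Z)(x+y)$.}\\
By (\ref{eqM}), we have $[v_1,v_2,v_3]\ast v_4=q^Av_4$. Each of $x$ and $y$ occurs 12 times as $v_4$. The contribution is thus $24\,\langle x+y\rangle_{1,0}$, and we apply (GW3).\medskip

\noindent\underline{Step 4}: \textit{The three traces contribute $\chi(Z)-2\tau$.}\\
The first trace is $q^A\str M_{1,v_4}$, which vanishes by (GW2). The second is $q^A\str M_1=q^A\chi(Z)$ for each of the 24 permutations, so it contributes $\chi(Z)$. In the third trace, the mixed permutations give $M_{x,y}M_{x,y}=0$. By (\ref{eqmult}) and (\ref{eqM}), each of the remaining 8 gives $\str(M_{x,x}M_{y,y})=q^A\tau$. The contribution is $-\frac14\cdot8\,\tau=-2\tau$.\medskip

The four contributions add up to zero, which is the claim.
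\end{proof}

\begin{theo}\label{theochi}
For every Liouville filling $W$, we have $\chi(Z)=\chi(Y)$.
\end{theo}
\begin{proof}
Eliminating $\tau$ from Propositions \ref{propzero} and \ref{propone} gives
\[\chi(Z)=4\chi(B)-\int_Zc_{n-1}(Z)\,(x+y).\]
Recall that $n-1=m$. By Discussion \ref{disY}, we have $TZ|_D\cong TB\oplus\C$ and $TZ|_{D'}\cong TB\oplus L^{-1}$. The class $c_1(L)$ is dual to $F$, whose normal bundle in $B$ is trivial. Therefore
\[\int_Zc_m(Z)\,x=\chi(B),\qquad\int_Zc_m(Z)\,y=\chi(B)-\int_Fc_{m-1}(B)=\chi(B)-\chi(F).\]
We obtain $\chi(Z)=2\chi(B)+\chi(F)$, which equals $\chi(Y)$ by (\ref{eqchiY}).
\end{proof}

\section{Fillings of Brieskorn manifolds}\label{secfill}
In this section, we deduce the Main Theorem and its corollary from Theorem \ref{theochi}. The rest of the argument is topological.

\subsection{Proof of the Main Theorem}
We use the following form of Wall's classification.

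\begin{theo}[\textbf{Wall, \cite{Wall}}]\label{theowall}
Let $n\geq3$. A compact oriented $(n-1)$-connected $2n$-manifold $W$ whose boundary is a homotopy sphere is determined up to diffeomorphism by the isomorphism class of the triple consisting of $H_n(W;\Z)$, the unimodular intersection form, and the map $\alpha:H_n(W;\Z)\to\pi_{n-1}(SO(n))$ which assigns to an embedded sphere its normal bundle.
\end{theo}

\begin{proof}[Proof of the Main Theorem]~\\
\textit{a)} The manifolds $Z$ and $Y$ agree outside $W$ and $V$. Hence $\chi(W)-\chi(V)=\chi(Z)-\chi(Y)$, which vanishes by Theorem \ref{theochi}.\medskip

\noindent\textit{b)} A Stein filling $W$ has no homology above degree $n$, and $H_n(W;\Z)$ is free. It is built from $\Sigma$ by attaching handles of index at least $n$, so the pair $(W,\Sigma)$ is $(n-1)$-connected. In particular, $W$ is simply connected and $H_k(\Sigma;\Z)\to H_k(W;\Z)$ is onto for $k\leq n-1$. If $\Sigma$ is a rational homology sphere, we find $b_k(W)=0$ for $k\neq0,n$. Then a) gives $b_n(W)=\mu$.\medskip

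\noindent\textit{c)} Now the same argument shows that $W$ is $(n-1)$-connected with $H_n(W;\Z)\cong\Z^\mu$. So $W$ is homotopy equivalent to a wedge of $\mu$ spheres of dimension $n$, as is $V$.

The restriction of the complex bundle $TW$ to an embedded $n$-sphere is classified by an element of $\pi_{n-1}(U)$. This group is zero for $n$ odd. For $n$ even, it is infinite cyclic and detected by $c_{n/2}$. Under our hypotheses, the restriction is therefore trivial, and the normal bundle of the sphere is stably trivial. Thus $\alpha$ takes values in the cyclic group generated by $TS^n$. The same holds for $V$. By Theorem \ref{theowall}, it remains to compare the triples of $W$ and $V$.\medskip

\noindent\underline{Case 1}: \textit{$n$ is odd.}\\
A unimodular skew-symmetric form is determined by its rank. For $n=3,7$, the bundle $TS^n$ is trivial, so $\alpha=0$ and we are done. Otherwise, $TS^n$ has order 2, and $\alpha$ is a quadratic refinement of the intersection form modulo 2. The triple is then determined by its rank and its Arf invariant, so there are at most two possibilities. The boundary is the standard sphere if the Arf invariant is $0$, and the Kervaire sphere if it is $1$ \cite{KeM}. For $n\neq15,31,63$, these two spheres are not diffeomorphic \cite{Bro,HHR}. As $W$ and $V$ have the same boundary, their Arf invariants agree.\medskip

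\noindent\underline{Case 2}: \textit{$n$ is even and $c_{n/2}(W)=0$.}\\
Here, $TS^n$ has infinite order and Euler number 2. So the intersection form is even and determines $\alpha$. We claim that $W$ and $V$ have the same signature.

Consider the closed oriented manifold $X:=W\cup_\Sigma(-V)$. Both $TW$ and $TV$ restrict on $\Sigma$ to $\xi\oplus\C$, where $\C$ is spanned by the outward normal. They glue to a complex vector bundle $E$ over $X$, which is stably isomorphic to $TX$ as a real bundle. Vector fields on $W$ and $V$ which equal the outward normal along $\Sigma$ glue to a section of $E$. Counting its zeros and using a), we find
\[\int_Xc_n(E)=\chi(W)-\chi(V)=0.\]
Moreover, $c_{n/2}(E)=0$, since $H^n(X)=H^n(W)\oplus H^n(V)$. The cohomology of $X$ lives in the degrees $0,n,2n$, so all Chern classes of $E$ of positive degree vanish. Hence the Pontryagin numbers of $X$ vanish, and the signature theorem gives $\sigma(W)-\sigma(V)=\sigma(X)=0$.

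Indefinite even unimodular forms are determined by rank and signature. The form of $V$ is definite only for simple singularities \cite{Dur}, and among these it is unimodular only for $E_8$. In rank 8, a definite even unimodular form is also determined by its signature. So the two triples are isomorphic.
\end{proof}

\subsection{Consequences}
\begin{cor}\label{cormilnor}
Let $\Sigma$ be as in the Main Theorem, and let $\Sigma'$ be the link of an isolated hypersurface singularity of the same dimension, with Milnor number $\mu'$.
\begin{itemize}
\item[i.] If $\Sigma'$ is contactomorphic to $\Sigma$, then $\mu'=\mu$.
\item[ii.] If $\Sigma$ is a rational homology sphere and there is a Weinstein cobordism with negative end $\Sigma'$ and positive end $\Sigma$, then $\mu'\leq\mu$.
\end{itemize}
\end{cor}
\begin{proof}
Let $V'$ be the Milnor fibre of $\Sigma'$. In case i., $V'$ is a Liouville filling of $\Sigma$, and we apply a). In case ii., we attach the cobordism to $V'$. The result $W$ is a Weinstein filling of $\Sigma$. The proof of b) uses only the bound on the indices of the handles, so $b_n(W)=\mu$. For the same reason, $H_{n+1}(W,V')=0$. Hence $H_n(V')$ injects into $H_n(W)$.
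\end{proof}

\begin{ex}~
\begin{itemize}
\item For $n\geq3$, the number $\prod(a_k-1)$ is a contact invariant of $\Sigma_{(2,2,a_2,\dots,a_n)}$. In particular, the manifolds $\Sigma_{(2,\dots,2,k)}$ are pairwise non-contactomorphic. This recovers, without Floer or contact homology, the distinctions obtained in \cite{Ust}, in \cite{Ueb} for $\Sigma_{(2,2,2,2l)}$, and in \cite{Fau} for $\Sigma_{(2,2,2,k)}$ with $k$ odd.
\item For coprime $k,l\geq2$, the manifold $\Sigma_{(2,2,k,l)}$ is diffeomorphic to $S^5$ \cite{Bri}. Each of its Stein fillings is diffeomorphic to the connected sum of $\frac12(k-1)(l-1)$ copies of $S^3\times S^3$, with an open ball removed.
\item The homotopy spheres $\Sigma_{(2,2,2,a_3,\dots,a_n)}$ which are used in \cite{Fau} to produce exotic contact structures have only one Stein filling up to homotopy equivalence.
\end{itemize}
\end{ex}

\begin{rem}~
\begin{itemize}
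\item Exactness cannot be dropped in a), as blowing up a point of $V$ changes the Euler characteristic.
\item For Liouville fillings which are not Stein, we obtain only the Euler characteristic and not the individual Betti numbers.
\item We do not know whether $c_{n/2}(W)$ always vanishes for even $n$, nor whether the second diffeomorphism type occurs for $n=15,31,63$. We also make no claim about the symplectomorphism type of $W$.
\end{itemize}
\end{rem}

\appendix
\section{Conventions}\label{conventions}
\begin{itemize}
\item[$\Sigma$:] Contact structures are cooriented, and fillings induce the given coorientation. This is no restriction: replacing $\lambda$ by $-\lambda$ reverses the coorientation and preserves both the underlying manifold and the Stein condition.
\item[$n,m$:] Fillings have real dimension $2n\geq6$. The base $B$ has complex dimension $m=n-1$.
\item[$ab$:] Juxtaposition of cohomology classes is the cup product, and $a\ast b$ is the quantum product with coefficients in $R$.
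\item[$j_\ast$:] The push-forward in cohomology is defined by Poincar\'e duality.
\item[$\str$:] The supertrace is the trace on even cohomology minus the trace on odd cohomology. All operators in this paper preserve the parity.
\end{itemize}

\begin{thebibliography}{99}
\bibitem{BGZ} K.~Barth, H.~Geiges and K.~Zehmisch, The diffeomorphism type of symplectic fillings, \textit{J. Symplectic Geom.} 17 (2019).
\bibitem{Bri} E.~Brieskorn, Beispiele zur Differentialtopologie von Singularit\"aten, \textit{Invent. Math.} 2 (1966).
\bibitem{Bro} W.~Browder, The Kervaire invariant of framed manifolds and its generalization, \textit{Ann. of Math.} 90 (1969).
\bibitem{CNP} C.~Caubel, A.~N\'emethi and P.~Popescu-Pampu, Milnor open books and Milnor fillable contact 3-manifolds, \textit{Topology} 45 (2006).
\bibitem{Dur} A.~Durfee, Fifteen characterizations of rational double points and simple critical points, \textit{Enseign. Math.} 25 (1979).
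\bibitem{EHX} T.~Eguchi, K.~Hori and C.-S.~Xiong, Quantum cohomology and Virasoro algebra, \textit{Phys. Lett. B} 402 (1997).
\bibitem{Fau} A.~Fauck, \textit{Rabinowitz-Floer homology on Brieskorn manifolds}, Dissertation, Humboldt-Universit\"at zu Berlin, 2016.
\bibitem{Fau2} A.~Fauck, On manifolds with infinitely many fillable contact structures, arXiv:1708.02858.
\bibitem{FO} K.~Fukaya and K.~Ono, Arnold conjecture and Gromov-Witten invariant, \textit{Topology} 38 (1999).
\bibitem{Get} E.~Getzler, Intersection theory on $\overline{\mathcal{M}}_{1,4}$ and elliptic Gromov-Witten invariants, \textit{J. Amer. Math. Soc.} 10 (1997).
\bibitem{HHR} M.~Hill, M.~Hopkins and D.~Ravenel, On the nonexistence of elements of Kervaire invariant one, \textit{Ann. of Math.} 184 (2016).
\bibitem{Hir} A.~Hirschi, Properties of Gromov-Witten invariants defined via global Kuranishi charts, preprint.
\bibitem{HS} A.~Hirschi and M.~Swaminathan, Global Kuranishi charts and a product formula in symplectic Gromov-Witten theory, \textit{Selecta Math.} 30 (2024).
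\bibitem{KeM} M.~Kervaire and J.~Milnor, Groups of homotopy spheres I, \textit{Ann. of Math.} 77 (1963).
\bibitem{KM} M.~Kontsevich and Yu.~Manin, Gromov-Witten classes, quantum cohomology, and enumerative geometry, \textit{Comm. Math. Phys.} 164 (1994).
\bibitem{KO} M.~Kwon and T.~Oba, Symplectic fillings of unit cotangent bundles of spheres and applications, preprint.
\bibitem{Laz1} O.~Lazarev, Contact manifolds with flexible fillings, \textit{Geom. Funct. Anal.} 30 (2020).
\bibitem{Laz2} O.~Lazarev, Maximal contact and symplectic structures, arXiv:1810.11728.
\bibitem{LT} J.~Li and G.~Tian, Virtual moduli cycles and Gromov-Witten invariants of general symplectic manifolds, in \textit{Topics in symplectic 4-manifolds}, International Press, 1998.
\bibitem{Liu} X.~Liu, Elliptic Gromov-Witten invariants and Virasoro conjecture, \textit{Comm. Math. Phys.} 216 (2001).
\bibitem{McD} D.~McDuff, Symplectic manifolds with contact type boundaries, \textit{Invent. Math.} 103 (1991).
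\bibitem{Mil} J.~Milnor, \textit{Singular points of complex hypersurfaces}, Princeton University Press, 1968.
\bibitem{Oba} T.~Oba, Higher-dimensional contact manifolds with infinitely many Stein fillings, arXiv:1608.01427.
\bibitem{OO} H.~Ohta and K.~Ono, Simple singularities and symplectic fillings, \textit{J. Differential Geom.} 69 (2005).
\bibitem{Ueb} P.~Uebele, Symplectic homology of some Brieskorn manifolds, \textit{Math. Z.} 283 (2016).
\bibitem{Ust} I.~Ustilovsky, Infinitely many contact structures on $S^{4m+1}$, \textit{Internat. Math. Res. Notices} (1999).
\bibitem{Wall} C.~T.~C.~Wall, Classification of $(n-1)$-connected $2n$-manifolds, \textit{Ann. of Math.} 75 (1962).
\bibitem{Zho1} Z.~Zhou, Vanishing of symplectic homology and obstruction to flexible fillability, arXiv:1710.02936.
\bibitem{Zho2} Z.~Zhou, A note on contact manifolds with infinite fillings, arXiv:2304.11804.
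\bibitem{Zho3} Z.~Zhou, Symplectic $\mathbb{CP}^n$ recognition and filling rigidity via Rabinowitz Floer homology, arXiv:2611.23833.
\end{thebibliography}

\end{document}
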